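# An h-Principle for Linear Multi-Point Relations and Optimal Dimensions for $k$-Regular Maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Many conditions on a map $f:M\to\mathbb R^N$ say that its values and derivatives at any $k$ points are linearly independent. We prove an h-principle for such conditions, extended to colliding points, at every multiplicity and every order. If $\dim M=m$ and the dimension count gives generic solutions in $\mathbb R^D$, then the map from solutions to formal solutions is $(m-2(D-N)-1)$-connected. For two points and order zero, this is Haefliger's embedding theorem with its sharp range.

For $k$-regular maps with $k\ge3$, we show that the range can be doubled. When $N\ge(k-1)(m+1)+2$, an $m$-dimensional polyhedron has a $k$-regular map to $\mathbb R^N$ if and only if a space of signed measures with at most $k$ atoms has an odd map to $S^{N-1}$. It follows that for even $k$ with $4\le k\le m$, every closed connected $m$-manifold has a $k$-regular map to $\mathbb R^{km+1}$. This is optimal when $m$ is a power of two.

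**Contents**

1. Introduction
2. Linear relations
3. The h-principle
4. $k$-regular maps beyond the metastable range
5. Optimal dimensions for closed manifolds

Appendix A. Semialgebraic sets

## 1. Introduction

A *multi-point relation* is a condition on a map $f:M\to\mathbb R^N$ that compares its values and derivatives at several points. Injectivity is the simplest one. One may also ask that any $k$ points have linearly independent images (*$k$-regular maps*), or that any $k$ tangent spaces be linearly independent (*$k$-fold immersions*) or affinely independent (*$k$-skew embeddings*). These conditions cannot be checked on germs, and they need not survive small perturbations, because the points may be arbitrarily close together.

Gootjes-Dreesbach [GD25] constructs weighted blow-ups of configuration spaces in order to study differential relations at more than one point. The underlying question goes back to Gromov [Gr86, pp. 51–52]: when does such a relation satisfy an h-principle? In this article, we answer it in the metastable range for relations that express linear independence. We then go past that range for $k$-regular maps.

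**A motivating example.** Suppose we want functions $f_1,\dots,f_N$ which, together with the constants, can match arbitrary $r$-jets at any two points. This fails exactly when they are all annihilated by a non-zero combination $\lambda$ of derivatives of order at most $r$ at two points, with $\lambda(1)=0$. The relation is thus described by a set of distributions.

*Collisions.* Let the two points collide along the first coordinate axis. The distributions of order at most $r$ supported on them converge to the span of
$$\partial_1^{\,i}\partial^\beta,\qquad i+2|\beta|\le 2r+1,$$
where $\beta$ is a multi-index in the other variables. The limit is governed by the weights $(1,2,\dots,2)$, as one expects from the point of view of [GD25]. For more points, we do not attempt to resolve all collisions. It is enough to take the closure $\Lambda$ of our set of distributions and to know that it is semialgebraic.

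*Formal solutions.* A solution $f$ gives a continuous, odd, nowhere vanishing map $\lambda\mapsto\lambda(f)$ on $\Lambda\setminus\{0\}$. A formal solution is any continuous map with the last two properties.

**Removing singularities.** Following Gromov and Eliashberg [GE71], we replace the coordinates of a formal solution $F$ by functions, one at a time. A function $h$ can replace $F_j$ if $\lambda(h)$ has the sign of $F_j(\lambda)$ on the set $Z$ where the other coordinates vanish. Up to scaling, $Z$ has dimension $D-N$, where $D=\dim\Lambda$.

If $2(D-N)<m$, the elements of $Z$ have disjoint supports and $h$ can be built locally. For embeddings this is the end of the method, since triple points appear next. For $k$-regular maps with $k\ge3$ we find a different behaviour. The supports do overlap, but they form a forest as long as $D-N<m$. Along a forest, the conditions on $h$ can be solved successively.

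**Earlier work.** The metastable theory of embeddings is due to Haefliger [Hae63] and, for polyhedra, to Weber [We67]. Szűcs [Sz82] applied removal of singularities to Haefliger's theorem. Harrison [Har20] used the method to show that every $m$-manifold has a 2-fold immersion in $\mathbb R^{4m-1}$, and proposed a general framework for conditions on configuration spaces as a goal. H-principles for other kinds of multi-point conditions are known for multiple intersections [MW16] and for delay relations [Del]. We know of no earlier one for linear independence at three or more points.

The study of $k$-regular maps began with Borsuk [Bo57]. General position gives $N=k(m+1)$ for any $m$-dimensional polyhedron, and for even $k$ this is optimal among polyhedra [BRS60, Bog02]. There is a large literature on obstructions, including [CH78, Han96, BCCLZ21]. Buczyński, Januszkiewicz, Jelisiejew and Michałek [BJJM19] construct $k$-regular maps $\mathbb R^m\to\mathbb R^{(m+1)(k-1)}$ by controlling limits of secant spaces. For arbitrary closed manifolds and even $k\ge4$, the best upper bound we know of is the general position one.

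**Summary of Results.** Our main result holds for all *linear relations* (Definition 2.1.1).

> **Main Theorem** (see 3.1.1). *Let $\Lambda$ be a linear relation of dimension $D$ on a closed $m$-manifold. The map from solutions to formal solutions with values in $\mathbb R^N$ is $(m-2(D-N)-1)$-connected.*

This applies to all of the conditions above, taken together with their limits at collisions. The connectivity cannot be raised in general. As an application, interpolation of $r$-jets at $k$ points is possible one dimension below general position (Corollary 3.5.1).

For $k$-regular maps in Borsuk's sense, with no condition at collisions, we obtain a complete criterion in twice the range. Let $K_k(X)$ be the space of measures $\sum_{i=1}^k a_i\delta_{x_i}$ with $\sum|a_i|=1$.

> **Theorem** (see 4.1.1). *Let $k\ge3$ and $N\ge(k-1)(m+1)+2$. A compact polyhedron $X$ of dimension at most $m$ has a $k$-regular map to $\mathbb R^N$ if and only if there is an odd map $K_k(X)\setminus\{0\}\to S^{N-1}$.*

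We use it to prove the $k$-regular analogue of the strong Whitney embedding theorem.

> **Theorem** (see 5.2.1 and 5.3.1). *Let $k\ge4$ be even and $m\ge k$. Every closed $m$-manifold with $c$ components has a $k$-regular map to $\mathbb R^N$ for $N=km+\min(c,k/2)$. If $m$ is a power of two, this value is optimal for every $c$.*

For instance, every closed connected 4-manifold has a 4-regular map to $\mathbb R^{17}$, while $\mathbb{RP}^4\#\mathbb{RP}^4$ has none to $\mathbb R^{16}$. General position gives $\mathbb R^{20}$.

The last two theorems produce continuous maps, which need not be smooth. We do not treat non-linear relations, and we do not know whether the range of Theorem 4.1.1 is optimal.

**Structure of this article.** Section 2 introduces linear relations, and Section 3 proves the main theorem. Section 4 proves the criterion for $k$-regular maps and is independent of Section 3. Section 5 computes the resulting dimensions. Appendix A lists the facts (A1)–(A4) about semialgebraic sets that we use.

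**Notation & Conventions.** Manifolds called $M$ are smooth and closed. By the Nash–Tognoli theorem, we regard $M$ as a non-singular algebraic subset of some $\mathbb R^a$. For $X\subseteq\mathbb R^a$, let $P_d$ be the space of restrictions to $X$ of polynomials of degree at most $d$, equipped with a Euclidean norm. A *generic* element of $P_d$ is one outside a proper algebraic subset. A set of negative dimension is empty.

## 2. Linear relations

We first define linear relations and their formal solutions. We then show that every natural independence condition becomes a linear relation once collisions are added.

### 2.1. Solutions and formal solutions

Let $m=\dim M$, and consider distributions on $M$ whose order and number of support points are bounded. For large $d$, such a distribution is determined by its restriction to $P_d$. Its support and its coefficients at the support points are semialgebraic functions of that restriction.

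**2.1.1. Definition.** A **linear relation** on $M$ is a set $\Lambda$ of distributions, closed under multiplication by real numbers, such that the following hold.

1. The orders and the numbers of support points of its elements are bounded.
2. For all large $d$, its image in $P_d^*$ is closed and semialgebraic, and the pairing $\Lambda\times C^\infty(M)\to\mathbb R$ is continuous for the topology induced from $P_d^*$.
3. With $D:=\dim\Lambda$, the set $\{\lambda\in\Lambda\mid x\in\operatorname{supp}\lambda\}$ has dimension at most $D-m$ for every $x\in M$.

We fix a large $d$ and write $S\Lambda$ for the unit sphere of $\Lambda$ in $P_d^*$. It is compact and of dimension $D-1$. For every polynomial $g$, of any degree, $\lambda\mapsto\lambda(g)$ is a continuous semialgebraic function on $S\Lambda$.

**2.1.2. Definition.** A **solution** of $\Lambda$ is a map $f\in C^\infty(M,\mathbb R^N)$ with $\lambda(f)\ne0$ for all $\lambda\in S\Lambda$. A **formal solution** is a continuous odd map $S\Lambda\to\mathbb R^N\setminus\{0\}$.

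These form spaces $\operatorname{Sol}_N(\Lambda)$ and $\operatorname{FSol}_N(\Lambda)$, with the $C^\infty$ and the uniform topology. Evaluation maps the first to the second. By (A1), solutions exist whenever $N\ge D$.

### 2.2. Adding collisions

We control collisions by Kergin interpolation, as is done in [AL23, GS24]. Given $n+1$ nodes $z$ in $\mathbb R^a$, possibly repeated, this is a linear map $K_z$ from $C^n(\mathbb R^a)$ to polynomials of degree at most $n$. The polynomial $K_zf$ depends continuously on $(z,f)$, and it has the same $r$-jet as $f$ at each node that occurs at least $r+1$ times [Ke80, Mi80].

**2.2.1. Proposition.** *Let $\Lambda^\circ$ be a set of distributions of order at most $r$ with at most $k$ support points. Assume it is invariant under scalars and diffeomorphisms, and semialgebraic in $P_d^*$ for all large $d$. Then the set $\Lambda$ of weak limits of sequences in $\Lambda^\circ$ is a linear relation, and $\dim\Lambda=\dim\Lambda^\circ$.*

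*Proof.* Put $n=k(r+1)-1$. For $x\in M^k$ define $I_x:C^\infty(M)\to P_n$ as follows. Extend a function to $\mathbb R^a$ using a fixed tubular neighbourhood and cut-off, interpolate at the $x_i$ repeated $r+1$ times each, and restrict to $M$. Call $x$ a *carrier* of $\lambda$ if $\lambda=\lambda\circ I_x$ and $\operatorname{supp}\lambda\subseteq\{x_1,\dots,x_k\}$. Every element of $\Lambda^\circ$ has a carrier, and a distribution with a carrier has order at most $n$.

Suppose that distributions $\lambda_j$ have carriers $x^j$, and that their restrictions to $P_d$ converge to $\ell$, where $d\ge n$. Pass to a subsequence with $x^j\to x$. Whenever $f_j\to f$ in $C^\infty(M)$, we have
$$\lambda_j(f_j)=\lambda_j(I_{x^j}f_j)\longrightarrow \ell(I_xf).$$
So the subsequence converges weakly to a distribution that restricts to $\ell$ and has carrier $x$.

It follows that all elements of $\Lambda$ have carriers, which gives condition (1). It also follows that the image of $\Lambda$ in $P_d^*$ is the closure of that of $\Lambda^\circ$. For large $d$, a distribution with a carrier is determined by its restriction, so the displayed limit gives continuity of the pairing. This proves (2) and the equality of dimensions.

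The set $\{(\lambda,x)\mid\lambda\in\Lambda,\ x\in\operatorname{supp}\lambda\}$ has dimension at most $D$. By invariance, its fibres over the points of one component of $M$ are homeomorphic to each other. They therefore have dimension at most $D-m$. ∎

**2.2.2. Examples.**

1. Let $\Lambda_{k,r}$ be the closure of the distributions of order at most $r$, with at most $k$ support points, that annihilate constants. Here $D=k\big(m+\binom{m+r}{r}\big)-1$. The components of a solution, together with the constants, interpolate arbitrary $r$-jets at any $k$ points. For $r=1$, solutions are $k$-skew embeddings [GT08, St06].
2. The relation $\Lambda_{2,0}$ consists of the multiples of the $\delta_x-\delta_y$ and of the tangent vectors. Its solutions are the embeddings, $D=2m+1$, and $S\Lambda_{2,0}$ is the spherical blow-up of the diagonal in $M^2$.
3. The sums of $k$ tangent vectors, based at arbitrary points, generate a relation with $D=2km$. Its solutions are $k$-fold immersions. △

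## 3. The h-principle

We state the main theorem in Subsection 3.1. Subsection 3.2 puts the singular set in general position, and Subsection 3.3 constructs a function with prescribed signs on it. The proof is assembled in Subsection 3.4 and applied in Subsection 3.5.

### 3.1. Statement

**3.1.1. Theorem.** *Let $\Lambda$ be a linear relation of dimension $D$ on a closed $m$-manifold. Then $\operatorname{Sol}_N(\Lambda)\to\operatorname{FSol}_N(\Lambda)$ is $(m-2(D-N)-1)$-connected. In particular, every formal solution is homotopic to a solution if $2(D-N)<m$.*

**3.1.2. Remark.** For embeddings the connectivity is $2N-3m-3$, as in [Hae63]. This is sharp. For $M=S^{4l-1}$ and $N=6l$ the space of formal solutions is connected, but there are infinitely many isotopy classes of embeddings [Hae62]. △

Until the end of Subsection 3.4, $B$ is a closed disc of dimension $p$, where
$$p+2(D-N)<m.\tag{3.1}$$
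We put $c:=m-(D-N)$, which is positive.

### 3.2. General position

Let $x\in\operatorname{supp}\lambda$, let $\lambda_x$ be the part of $\lambda$ supported at $x$, and let $q$ be its order. The **symbol** $\sigma_{\lambda,x}$ is the non-zero homogeneous polynomial of degree $q$ on $T_x^*M$ determined by
$$\lambda_x(\psi u^q)=\psi(x)\,\sigma_{\lambda,x}(d_xu)\qquad\text{whenever }u(x)=0.\tag{3.2}$$

**3.2.1. Lemma.** *Let $\pi:T\to W$ be a linear map with $\dim\ker\pi\le N-1-c$, and let $\sigma$ be a non-zero polynomial on $W^*$. Call $A\in\operatorname{Hom}(T,\mathbb R^{N-1})$ bad if $\sigma$ vanishes on the annihilator of $\pi(\ker A)$. The bad maps form a set of codimension at least $c$.*

*Proof.* Write $T=\ker\pi\oplus T_1$ and identify $T_1$ with $\pi(T)$. Let $V\subseteq T_1^*$ consist of the forms all of whose extensions to $W$ are zeros of $\sigma$. This is a proper algebraic subset.

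Fix $A|_{\ker\pi}$, and choose independent linear forms $\eta_1,\dots,\eta_c$ on $\mathbb R^{N-1}$ that vanish on its image. Any extension $\xi$ of $\eta_iA|_{T_1}$ to $W$ satisfies $\xi\pi=\eta_iA$, so it annihilates $\pi(\ker A)$. If $A$ is bad, then $\eta_iA|_{T_1}\in V$ for every $i$. The map $A|_{T_1}\mapsto(\eta_iA|_{T_1})_i$ is a linear surjection onto $(T_1^*)^c$, which gives the claim. ∎

Let $G:B\times S\Lambda\to\mathbb R^{N-1}$ be continuous and semialgebraic. For $g\in P_d^{N-1}$, set
$$G_g(t,\lambda):=G(t,\lambda)+\lambda(g),\qquad Z_t:=\{\lambda\in S\Lambda\mid G_g(t,\lambda)=0\}.$$
Let $\mathcal I$ be the set of $(t,\lambda,x)\in B\times S\Lambda\times M$ with $x\in\operatorname{supp}\lambda$. By (A2), we can partition $\mathcal I$ into strata on which $G$ is smooth and the projections to $(t,x)$ and to $(t,\lambda)$ have constant rank. The second projection has finite fibres, so it is an immersion on each stratum.

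**3.2.2. Proposition.** *For generic $g$, the following hold for all $t\in B$.*

1. *If $\lambda,\lambda'\in Z_t$ and $\lambda'\ne\pm\lambda$, then their supports are disjoint.*
2. *Let $Y$ be a submanifold of a stratum, along which $t$ is constant and $G_g=0$. At each $(t,\lambda,x)\in Y$ there is a $\xi\in T_x^*M$ that annihilates the projection of the tangent space of $Y$ and satisfies $\sigma_{\lambda,x}(\xi)\ne0$.*

*Proof. Regarding (1):* By Definition 2.1.1(3), the triples $(t,\lambda,\lambda')$ with a common support point form a set of dimension at most $p+m+2(D-1-m)$. If $\lambda'\ne\pm\lambda$, the two are linearly independent on $P_d$. The vanishing of $G_g$ at both is then a condition of codimension $2(N-1)$ on $g$. The difference of these numbers is $p+2(D-N)-m<0$, so (A1) applies.

*Regarding (2):* At a point $s=(t,\lambda,x)$ of a stratum, let $T$ be the kernel of $dt$ in the tangent space, and let $\pi=dx:T\to T_xM$. The kernel of $\pi$ is tangent to a fibre of the projection to $(t,x)$. Hence
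$$\dim\ker\pi\le D-1-m=N-1-c.$$
The map $d\lambda:T\to P_d^*$ is injective, and its image is orthogonal to $\lambda$. Therefore
$$g\longmapsto\big(G_g(s),\,dG_g|_T\big)\in\mathbb R^{N-1}\times\operatorname{Hom}(T,\mathbb R^{N-1})$$
is an affine surjection.

By Lemma 3.2.1, the set of $g$ for which $G_g(s)=0$ and $dG_g|_T$ is bad for $\sigma_{\lambda,x}$ has codimension at least $N-1+c$. We have $\dim\mathcal I\le p+D-1$, and
$$(p+D-1)-(N-1+c)=p+2(D-N)-m<0.$$
So for generic $g$ this happens at no point $s$. The tangent space of $Y$ lies in the kernel of $dG_g|_T$, and (2) follows. ∎

### 3.3. Prescribing signs

**3.3.1. Proposition.** *Let $g$ be as in Proposition 3.2.2, and let $Y\subseteq Z_t$ be a compact semialgebraic set that is disjoint from $-Y$. Then there is an $h\in C^\infty(M)$ with $\lambda(h)>0$ for all $\lambda\in Y$.*

*Proof.* We use induction on $n=\dim Y$, the empty set being trivial. The union $W$ of the supports of the elements of $Y$ has dimension at most $n$. Choose a semialgebraic map $x:Y\to W$ with $x(\lambda)\in\operatorname{supp}\lambda$. It is injective by Proposition 3.2.2(1).

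By (A2), there is a closed semialgebraic $Y'\subseteq Y$ of dimension less than $n$ such that $Y^\circ=Y\setminus Y'$ is a manifold with these properties:

- the map $x$ embeds $Y^\circ$ smoothly onto an open subset $Q$ of $W$;
- the order of $\lambda$ at $x(\lambda)$ is locally constant on $Y^\circ$, and the symbol there is continuous;
- the points $(t,\lambda,x(\lambda))$ lie locally in a single stratum.

By induction, there is an $h'$ that is positive on $Y'$.

Fix $\lambda_0\in Y^\circ$, and let $q$ be its order at $x_0=x(\lambda_0)$. Proposition 3.2.2(2) provides a function $u$ near $x_0$ that vanishes on $Q$ and has $\sigma_{\lambda_0,x_0}(du)\neq0$. Choose a neighbourhood $O$ of $x_0$ with $O\cap W\subseteq Q$. Take it so small that, whenever $x(\lambda)\in O$, the order is $q$ and $\sigma_{\lambda,x(\lambda)}(du)$ has a fixed sign $\epsilon$. Let $\psi\ge0$ be a bump function supported in $O$ with $\psi(x_0)>0$, and put $h_0=\epsilon\psi u^q$.

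Suppose $\lambda\in Y$ has a support point in $O$. That point is $x(\lambda')$ for some $\lambda'\in Y^\circ$, and disjointness of supports gives $\lambda=\lambda'$. So $x(\lambda)$ is the only support point of $\lambda$ in $O$. Equation (3.2) now shows that $\lambda(h_0)\ge0$ on all of $Y$, and that $\lambda_0(h_0)>0$.

The set $\{\lambda\in Y\mid\lambda(h')\le0\}$ is compact and lies in $Y^\circ$. Finitely many of the functions $h_0$ thus have a sum that is positive on it. Adding a large multiple of this sum to $h'$ gives $h$. ∎

### 3.4. Proof of the main theorem

A *family* is a continuous map $F:B\times S\Lambda\to\mathbb R^N\setminus\{0\}$, odd in $\lambda$, together with a continuous map $f:\partial B\to C^\infty(M,\mathbb R^N)$ such that $F(t,\lambda)=\lambda(f_t)$ over $\partial B$. Call it *$j$-holonomic* if the first $j$ components of $f$ are extended continuously over $B$, with the same identity holding for these components. We must deform every family to an $N$-holonomic one. It suffices to pass from $j-1$ to $j$.

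*Step 1: Approximation.* Since $B\times S\Lambda$ is compact, small changes of a family are realized by linear homotopies. We use them to make the $F_i$ with $i\ne j$ semialgebraic.

For $i<j$, approximate $f_i$ by a polynomial in $(t,x)$. For $i>j$, do the same over $\partial B$, obtaining a polynomial $\tilde f_i$. The odd function $F_i-\lambda(\tilde f_{i,t})$ is small over $\partial B$. It can therefore be approximated by $1-|t|^2$ times a polynomial in $(t,\lambda)$ that is odd in $\lambda$.

Now put $G=(F_i)_{i\ne j}$, and add a small generic $g$ to these components of both $F$ and $f$. The family is still $(j-1)$-holonomic, and Proposition 3.2.2 holds.

*Step 2: Replacement.* The function $F_j$ has no zeros on $Z_t$. Hence
$$Z_t^+:=\{\lambda\in Z_t\mid F_j(t,\lambda)>0\}$$
is a union of components of $Z_t$. It is compact and semialgebraic, and $Z_t$ is the disjoint union of $Z_t^+$ and $-Z_t^+$.

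Proposition 3.3.1 gives, for each $t$, a function that is positive on $Z_t^+$. By compactness, the same function works for nearby parameters. A partition of unity on $B$ then yields a continuous $h:B\to C^\infty(M)$ with $\lambda(h_t)>0$ for all $\lambda\in Z_t^+$.

Interpolate linearly from $F_j$ to $\lambda(h_t)$, and over $\partial B$ from $f_j$ to $h$. Where all other components vanish, the two ends have the same sign. So this is a homotopy of families, and it ends at a $j$-holonomic one. ∎

### 3.5. Interpolation of jets

**3.5.1. Corollary.** *Let $M$ be connected, and let $m\ge3$, $k\ge2$ and $r\ge1$. Put $D=k\big(m+\binom{m+r}{r}\big)-1$. Then $\Lambda_{k,r}$ has a solution in $\mathbb R^{D-1}$, and its space of solutions in $\mathbb R^D$ is connected. In particular, $M$ has a $k$-skew embedding in $\mathbb R^{k(2m+1)-2}$.*

The general position bound for $k$-skew embeddings is $k(2m+1)-1$ [St06].

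*Proof.* The space $P\Lambda=S\Lambda_{k,r}/\pm$ has dimension $D-1$. By Theorem 3.1.1 and obstruction theory, it suffices to show that $H^{D-1}(P\Lambda)$ vanishes for all local coefficients.

Let $C$ be the unordered configuration space of $k$ points, enlarged by a boundary on which exactly two points have collided along a recorded line. Over the interior, the distributions of order at most $r$ that are supported on the configuration and annihilate constants form a vector bundle $E$. We first extend $E$ over $C$.

After a linear shear of local coordinates, depending continuously on the pair, two nearby points are $z$ and $z+\tau e_1$. For each multi-index $\beta$ in the other variables with $|\beta|\le r$, consider the successive divided differences of $\partial^\beta f$ in the first variable. Use each of the two nodes $r+1-|\beta|$ times. For $\tau>0$, these functionals form a basis of the distributions of order at most $r$ on the pair. At $\tau=0$ they become the independent functionals $\partial_1^i\partial^\beta/i!$ with $i+2|\beta|\le2r+1$. Thus $E$ extends, with fibres in $\Lambda_{k,r}$. The only one of these limits of order $2r+1$ is a multiple of $\partial_1^{2r+1}$, so an element of that order determines the line of collision.

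Let $E'\subseteq\mathbb P(E)$ consist of the elements whose support is the whole configuration and which, over $\partial C$, have order $2r+1$. A limit of distributions of order at most $r$ at a single point has order at most $r$. It follows that $E'$ is open. It is a $(D-1)$-manifold with non-empty boundary. It is connected, because in each fibre over the interior we removed only subspaces of codimension at least two. The map $E'\to P\Lambda$ is injective, and the image $U$ of its interior is dense.

We claim that this map is open. Let $\lambda_j\in U$ converge to the image $\lambda$ of $e\in E'$. Any limit of the supports in $M^k$ contains $\operatorname{supp}\lambda$, and contains a point of order $2r+1$ twice. So every subsequence of the $\lambda_j$ subconverges in $\mathbb P(E)$ to a preimage of $\lambda$ in $E'$, which must be $e$. The image of a compact neighbourhood of $e$ therefore contains all points of $U$ near $\lambda$. By density, it is a neighbourhood of $\lambda$.

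The complement of $E'$ in $P\Lambda$ lies in $\overline U\setminus U$, so it has dimension less than $D-1$. Hence $H_c^{D-1}(E')$ surjects onto $H^{D-1}(P\Lambda)$. By duality, the former group is $H_0(E',\partial E')=0$. ∎

## 4. $k$-regular maps beyond the metastable range

A continuous map is **$k$-regular** if any $k$ or fewer distinct points have linearly independent images. This is not an open condition, so the approximations of Section 3 are unavailable. Instead, we put each coordinate in general position when it is constructed and never change it again. Subsection 4.2 describes the resulting singular sets, and Subsection 4.3 solves linear equations on them.

### 4.1. Formal solutions

Let $X\subseteq\mathbb R^a$ be a compact semialgebraic set of dimension at most $m$, where $m\ge1$. Every compact polyhedron is of this form. We give
$$K_k(X)=\Big\{\sum_{i=1}^k a_i\delta_{x_i}\;\Big|\;x_i\in X,\ \sum|a_i|=1\Big\}$$
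the weak topology. The $x_i$ may coincide, so this space contains $0$. We put $\Sigma=K_k(X)\setminus\{0\}$.

For $d=k(m+1)$, restriction embeds $K_k(X)$ as a compact semialgebraic subset of $P_d^*$. We write $|\mu|$ for the norm in $P_d^*$. An element with exactly $k$ atoms has total variation one. The elements of $\Sigma$ with fewer atoms form a closed subset $A$ with
$$\dim A\le(k-1)(m+1).$$

**4.1.1. Theorem.** *Let $k\ge3$ and $N\ge(k-1)(m+1)+2$. Then $X$ has a $k$-regular map to $\mathbb R^N$ if and only if there is a continuous odd map $\Sigma\to S^{N-1}$. The $k$-regular map can be chosen semialgebraic.*

Necessity is clear, since $f$ is $k$-regular exactly when $\mu(f)\ne0$ on $\Sigma$. We keep the assumptions on $k$ and $N$ for the rest of this section.

### 4.2. The singular set is a forest

For $e\le m+1$ and $v\le ek$, let $T_{e,v}$ be the set of linearly independent $e$-tuples in $\Sigma\setminus A$ whose supports cover exactly $v$ points. Then
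$$\dim T_{e,v}\le vm+e(k-1).$$
We call the $T_{e,v}$ *test sets*, and we include $A$ as a test set of 1-tuples. All tuples in a test set remain independent on $P_d$.

**4.2.1. Definition.** A finite collection of semialgebraic functions on $\Sigma$ is **in general position** if the following holds for every test set $T$ of $e$-tuples and any $n$ functions of the collection. The tuples in $T$ on all of whose entries these functions vanish form a set of dimension at most $\dim T-en$.

By (A1), a collection stays in general position when we adjoin $\mu\mapsto G(\mu)+\mu(g)$. Here $G$ may be any semialgebraic function, and $g\in P_d$ is generic.

Let $F:\Sigma\to\mathbb R^N\setminus\{0\}$ be continuous, odd and semialgebraic, with components in general position. Fix $j$ and put
$$Z^+=\{\mu\in\Sigma\mid F_i(\mu)=0\text{ for }i\ne j,\ F_j(\mu)>0\}.$$
This set is closed in $\Sigma$, so $Z^+\cup\{0\}$ is compact. A family of distinct elements of $Z^+$ is *connected* if the intersection graph of their supports is connected.

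**4.2.2. Lemma.**

1. *Each element of $Z^+$ has exactly $k$ atoms. There is a $\kappa>0$ such that each has two atoms whose weights have absolute value at least $\kappa$.*
2. *A connected family in $Z^+$ has $e\le m$ elements, and its supports cover exactly $e(k-1)+1$ points.*

*Proof. Regarding (1):* Since $\dim A<N-1$, the set $Z^+$ misses $A$. If no $\kappa$ existed, a sequence in $Z^+$ would converge to some $\pm\delta_x$. This limit would lie in both $Z^+$ and $A$.

*Regarding (2):* Consider a linearly independent family of $e\le m+1$ elements of $Z^+$ that covers $v$ points. General position gives
$$vm+e(k-1)\;\ge\; e(N-1)\;\ge\; e(k-1)(m+1)+e,$$
that is,
$$m\big(v-e(k-1)\big)\ge e.\tag{4.1}$$
In particular $v\ge e(k-1)+1$. A connected family covers at most this many points. So if the family is also connected, equality holds, and (4.1) gives $e\le m$.

It remains to show that a connected family $\mu_1,\dots,\mu_e$ is independent. We use induction on $e$, ordering the family so that its initial segments are connected. Then $\mu_1,\dots,\mu_{e-1}$ are independent and $e-1\le m$.

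Suppose that $\mu_e$ is a combination of $s$ of them, with non-zero coefficients. The case $s=1$ is impossible, since total variations are one and $Z^+\cap-Z^+=\emptyset$. If $s\ge2$, then by (4.1) these $s$ supports cover $v\ge s(k-1)+1$ points. The number of points that lie in only one of the supports is at least
$$2v-sk\;\ge\; s(k-2)+2\;\ge\;2k-2\;>\;k.$$
All of these points are atoms of $\mu_e$, a contradiction. ∎

The last inequality is where we use $k\ge3$.

**4.2.3. Solving along a tree.** Order a connected family $\mu_1,\dots,\mu_e$ so that its initial segments are connected. By Lemma 4.2.2(2), the support of $\mu_l$ meets the earlier supports in at most one point. So $\mu_l$ has an atom $y_l$ outside them whose weight has absolute value at least $\kappa$.

For functions $u$ supported on $\{y_1,\dots,y_e\}$, the system $\mu_l(u)=b_l$ is triangular. Its unique solution satisfies
$$\max|u|\le C\max_l|b_l|,\tag{4.2}$$
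where $C$ depends only on $\kappa$ and $m$. △

### 4.3. Interpolation on the singular set

The uniform bound (4.2) lets us control measures that tend to zero, which is where collisions enter.

**4.3.1. Proposition.** *Let $Y\subseteq Z^+$ be semialgebraic with $Y\cup\{0\}$ compact. Let $\varphi$ be a continuous semialgebraic function on $Y\cup\{0\}$ with $\varphi(0)=0$. Then there is a continuous semialgebraic $h:X\to\mathbb R$ with $\mu(h)=\varphi(\mu)$ for all $\mu\in Y$.*

*Proof.* We use induction on $n=\dim Y$. Let $W$ be the closure of the union of the supports, so that $\dim W\le n$. Call the maximal connected families in $Y$ *clusters*. They have at most $m$ elements, so they are the classes of a semialgebraic equivalence relation.

Choose a semialgebraic set of representatives, and partition it into finitely many semialgebraic pieces $R_\alpha$. We can arrange that on each piece the elements $\mu_l(\rho)$ of the cluster of $\rho$, their atoms $x_i(\rho)$ and their weights are continuous semialgebraic functions of $\rho$. We can also arrange that the incidence pattern and the choices of Paragraph 4.2.3 are constant on each piece.

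The maps $x_i:R_\alpha\to W$, for all $i$ and $\alpha$, are injective and have disjoint images. By (A2), we can remove a subset of dimension less than $n$ from each $R_\alpha$ so that each $x_i$ maps the remainder $R_\alpha^\circ$ homeomorphically onto an open subset of $W$. Let $W^\circ$ be the union of these open sets, and let $Y^\circ$ be the union of the corresponding clusters.

The set $Y'=Y\setminus Y^\circ$ has dimension less than $n$. It consists of the elements of $Y$ supported in the closed set $W\setminus W^\circ$, so $Y'\cup\{0\}$ is compact. By induction, we can solve the problem on $Y'$. After subtracting this solution, we may assume that $\varphi$ vanishes on $Y'$.

On the atoms of each cluster in $Y^\circ$, define $h$ by solving $\mu_l(h)=\varphi(\mu_l)$ as in Paragraph 4.2.3. Put $h=0$ on $W\setminus W^\circ$. This function is semialgebraic, is continuous on $W^\circ$, and solves all the equations.

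To check continuity elsewhere, let $\rho_\nu\in R_\alpha^\circ$ be a sequence with $x_i(\rho_\nu)\to x\notin W^\circ$. Pass to a subsequence along which all atoms and all $\mu_l(\rho_\nu)$ converge. Suppose some $\mu_l(\rho_\nu)$ had its limit in $Y^\circ$. An atom of that limit lies in $W^\circ$ and is the limit of some $x_{i'}(\rho_\nu)$. The open images that make up $W^\circ$ are disjoint, so this atom lies in $x_{i'}(R_\alpha^\circ)$. Then $\rho_\nu$ converges in $R_\alpha^\circ$, which contradicts $x\notin W^\circ$.

All the limits therefore lie in $Y'\cup\{0\}$, and $\varphi(\mu_l(\rho_\nu))\to0$ for every $l$. By (4.2), $h(x_i(\rho_\nu))\to0$. So $h$ is continuous on $W$, and it extends to $X$ by (A3). ∎

### 4.4. Proof of the criterion

Suppose an odd map $\Sigma\to S^{N-1}$ is given. By (A4), there is an odd semialgebraic retraction of $\Sigma$ onto a compact set
$$\Sigma_\varepsilon:=\{\mu\in\Sigma\mid|\mu|\ge\varepsilon\}.$$
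Approximate the given map on $\Sigma_\varepsilon$ by an odd polynomial map, compose with the retraction, and rescale. This yields a continuous odd semialgebraic map $F$ with $|F(\mu)|=|\mu|$.

Add $\mu(g_i)$ to each component, where the $g_i\in P_d$ are chosen generically one after another, with $\sum|g_i|^2<1$. The resulting map, still called $F$, has no zeros, and its components are in general position.

Assume inductively that $F_i(\mu)=\mu(f_i)$ for $i<j$, with $f_i$ continuous and semialgebraic. Apply Proposition 4.3.1 to $Y=Z^+$ and $\varphi(\mu)=|\mu|$, obtaining $h$. Set $f_j=h+g$ for a generic $g\in P_d$ with $|g|<1$. Then
$$\mu(f_j)\ge(1-|g|)\,|\mu|>0\qquad\text{for }\mu\in Z^+.$$
The other components vanish simultaneously only on $Z^+\cup-Z^+$. Replacing $F_j$ by $\mu\mapsto\mu(f_j)$ therefore creates no zeros, and it preserves general position.

After $N$ steps we have $\mu(f)\ne0$ on $\Sigma$, so $f$ is $k$-regular. ∎

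## 5. Optimal dimensions for closed manifolds

We now construct the odd maps required by Theorem 4.1.1. By duality, the obstructions lie in the homology of a power of $M$ relative to the diagonals on which atoms can cancel. Subsection 5.1 shows that this homology vanishes in low degrees. Subsections 5.2 and 5.3 give matching upper and lower bounds.

### 5.1. Diagonals of a graph

Let $G$ be a finite simple graph. Assign a closed manifold to each vertex, with the same manifold at adjacent vertices. Let $M_G$ be their product, and let $\Delta_G\subseteq M_G$ be the union of the diagonals $x_v=x_w$ over all edges $vw$. The *rank* $\operatorname{rk}G$ is the number of vertices minus the number of components. The next proof uses deletion and contraction, as in [EH07].

**5.1.1. Lemma.** *Suppose that $G$ has an edge and that all the manifolds are $\ell$-connected, where $\ell\ge0$. Then $H_i(M_G,\Delta_G;\mathcal A)=0$ for $i<\operatorname{rk}G+\ell$ and every local system $\mathcal A$ on $M_G$.*

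*Proof.* We use induction on the number of edges. If an edge $e$ lies on a cycle, consider the exact sequence
$$H_i(M_G,\Delta_{G\setminus e})\to H_i(M_G,\Delta_G)\to H_{i-1}(M_{G/e},\Delta_{G/e}).$$
Both $G\setminus e$ and $G/e$ have an edge. Their ranks are $\operatorname{rk}G$ and $\operatorname{rk}G-1$, so the outer terms vanish.

Otherwise $G$ has a leaf $v$, with neighbour $w$. Let $G'$ be the graph obtained by removing $v$. The projection $M_G\to M_{G'}$ has fibre $M_v$ and the section $x_v=x_w$. The set $\Delta_G$ is the union of this section and the preimage of $\Delta_{G'}$. The relative Serre spectral sequence has
$$E^2_{s,t}=H_s\big(M_{G'},\Delta_{G'};H_t(M_v,\mathrm{pt};\mathcal A)\big).$$
This vanishes unless $s\ge\operatorname{rk}G-1$ and $t\ge\ell+1$. ∎

### 5.2. The upper bound

**5.2.1. Theorem.** *Let $k\ge4$ be even. Let $M$ be a closed manifold of dimension $m\ge2$ with $c$ components, all of them $\ell$-connected for some $\ell\ge0$. Then $M$ has a $k$-regular map to $\mathbb R^N$ whenever*
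$$N\ge km+\min(c,k/2)-\ell\qquad\text{and}\qquad N\ge(k-1)(m+1)+2.$$

For $\ell=0$ and $m\ge k$, the first inequality implies the second.

*Proof.* We use the notation of Section 4 with $X=M$, and put $D=k(m+1)$. By Theorem 4.1.1 and (A4), it suffices to find an odd map $\Sigma_\varepsilon\to\mathbb R^N\setminus\{0\}$ for some small $\varepsilon$.

*Step 1: Unbalanced measures.* The set $\Sigma\setminus A$ is a manifold of dimension $D-1$. Its components are indexed by the numbers $(p_i,q_i)$ of positive and negative atoms on each component $M_i$ of $M$. Let $U$ be the union of the *balanced* components, where $p_i=q_i$ for all $i$. The other components are exchanged in pairs by $\mu\mapsto-\mu$.

Since $\dim A<N-1$, a generic $f'\in P_d^{N-1}$ has $\mu(f')\ne0$ on $A$. On the closed set $\Sigma\setminus U$ we then have the odd nowhere vanishing map
$$\mu\longmapsto\big(\mu(f'),\ \pm\operatorname{dist}(\mu,A\cup\{0\})\big),$$
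where we choose opposite signs on the two components of each pair.

*Step 2: Duality.* Take $\varepsilon$ to be a regular value of $|\cdot|$ on $U$. The obstructions to extending our map over $\Sigma_\varepsilon$ lie in the groups
$$H_c^n\big((U\cap\Sigma_\varepsilon)/\pm\big),\qquad n\ge N,$$
with coefficients $\pi_{n-1}(S^{N-1})$ twisted by the antipodal map. By Poincaré–Lefschetz duality and excision, these are the groups
$$H_i\big(U/\pm,\ \{|\mu|<\varepsilon\}/\pm\big),\qquad i\le D-1-N,\tag{5.1}$$
with a further twist by the orientation system. Our assumptions on $N$ give
$$i\le m-2\qquad\text{and}\qquad i<k-\min(c,k/2)+\ell.\tag{5.2}$$

*Step 3: Reduction to a graph.* Fix a balanced component. Let $G$ be the disjoint union of the complete bipartite graphs $K_{p_i,p_i}$, with $M_i$ assigned to the vertices of the $i$-th one. Then
$$\operatorname{rk}G\ge k-\min(c,k/2).$$
Ordering the atoms gives a finite regular covering of our component of $U/\pm$ by $C\times\Omega$. Here $C\subseteq M_G$ is the set of tuples of distinct points, and $\Omega$ is the open simplex of absolute values of the weights. On this covering, the coefficients of (5.1) are pulled back from $M_G$. By the Cartan–Leray spectral sequence, it suffices to prove the vanishing of (5.1) there.

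For $x\in M_G$, let $\delta(x)$ be the minimum of $|\mu|$ over all weights in $\overline\Omega$. This function is continuous and semialgebraic. It vanishes exactly when a positive atom coincides with a negative one, that is, on $\Delta_G$. By (A4), the set $O=\{\delta<\varepsilon\}$ deformation retracts to $\Delta_G$ for small $\varepsilon$.

The open subset $\{|\mu|<\varepsilon\}$ of $C\times\Omega$ has convex fibres over $C$, and they are non-empty exactly over $C\cap O$. Our pair is therefore homotopy equivalent to $(C,C\cap O)$. The complement of $C$ in $M_G$ has codimension $m$. So for $i\le m-2$,
$$H_i(C,C\cap O)\cong H_i(M_G,O)\cong H_i(M_G,\Delta_G).$$
This vanishes by (5.2) and Lemma 5.1.1. ∎

### 5.3. The lower bound

**5.3.1. Theorem.** *Let $m\ge2$ be a power of two, let $k$ be even, and let $c\ge1$. There is a closed $m$-manifold with $c$ components that has no $k$-regular map to $\mathbb R^N$ for $N<km+\min(c,k/2)$.*

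The case $c\ge k/2$ also follows from [Han96].

*Proof.* Over the unordered configuration space of $k$ points, let $\xi$ be the rank $k$ bundle of measures supported on the configuration. As observed in [CH78], a $k$-regular map embeds $\xi$ in the trivial bundle of rank $N$. Thus $N\ge k+n$ whenever the dual Stiefel–Whitney class $\bar w_n(\xi)$ is non-zero. We use coefficients in $\mathbb Z/2$.

*The connected case.* Let $k=2j$, and let $M$ be the connected sum of $j$ copies of $\mathbb{RP}^m$. Choose disjoint copies $H_1,\dots,H_j$ of $\mathbb{RP}^{m-1}$, one in each summand. Since $m$ is a power of two, $\bar w(\mathbb{RP}^m)=(1+a)^{m-1}$ for the generator $a$. Hence $\bar w_{m-1}(M)[H_i]=1$.

Fix a Riemannian metric, and put
$$L=H_1\times\prod_{i=2}^j\mathbb P(TM|_{H_i}).$$
A point of $L$ determines $k-1$ points of $M$: the point of $H_1$, and the two ends of a short geodesic segment along each line. The associated bundle $\xi'$ on $L$ has total class $\prod_{i\ge2}(1+u_i)$, where the $u_i$ are the tautological classes.

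Let $C\subseteq L\times M$ consist of the pairs $(b,z)$ with $z$ in the configuration of $b$. It is the disjoint union of one copy of $L$ and $j-1$ double covers of $L$, and its normal bundle is $z^*TM$. Let $W$ be the projective blow-up of $L\times M$ along $C$, with exceptional divisor $E$. Then $\dim W=k(m-1)+1$.

We map $W$ to the configuration space of $k$ points. Fix a small $\eta>0$. If $x$ has distance at least $\eta$ from the configuration of $b$, send $(b,x)$ to their union. If $x=\exp_z(tv)$ with $|v|=1$ and $0\le t\le\eta$, replace the pair $\{z,x\}$ by the two points
$$z_\pm=\exp_z\big(\tfrac{t\pm\eta}{2}\,v\big).$$
At $t=0$ this pair is unchanged by $v\mapsto-v$, so the map is well defined on $W$.

The pull-back of $\xi'$ embeds in that of $\xi$, where near $E$ we send
$$\delta_z\longmapsto\frac{(\eta-t)\,\delta_{z_+}+(\eta+t)\,\delta_{z_-}}{2\eta}.$$
The quotient line bundle has a section that equals $\delta_x$ away from $E$ and $\frac t\eta(\delta_{z_+}-\delta_{z_-})$ near $E$. It vanishes transversely along $E$, so the first Stiefel–Whitney class of the quotient is the class $e$ dual to $E$.

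The restriction of $e$ to $E=\mathbb P(z^*TM)$ is the tautological class, and integrating $\sum_n e^n$ along the fibres gives $\bar w(z^*TM)$. Classes pulled back from $L$ evaluate to zero on $[W]$ for dimensional reasons. Therefore
$$\bar w(\xi)[W]=\Big(\bar w(\xi')\sum_{n\ge1}e^n\Big)[W]=\big(\bar w(\xi')\,\bar w(z^*TM)\big)[C].$$
On each double cover, $z^*TM$ is isomorphic to a bundle pulled back from $L$, so these parts contribute zero. The copy of $L$ contributes
$$\bar w_{m-1}(M)[H_1]\cdot\prod_{i\ge2}u_i^{2m-2}\big[\mathbb P(TM|_{H_i})\big]=\prod_{i=1}^j\bar w_{m-1}(M)[H_i]=1.$$
Hence $N\ge k+\dim W=km+1$.

*The general case.* Put $c'=\min(c,k/2)$, and write $k/2=j_1+\dots+j_{c'}$ with positive summands. Take the disjoint union of the corresponding connected sums, together with $c-c'$ spheres. The product of the manifolds $W$ maps to the configuration space of $k$ points, and $\xi$ pulls back to the direct sum of their bundles. Its dual class is thus non-zero in degree $k(m-1)+c'$. This gives $N\ge km+c'$. ∎

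## Appendix A. Semialgebraic sets

All sets and maps below are semialgebraic. The statements are standard consequences of the Tarski–Seidenberg, cell decomposition and Hardt triviality theorems; see [BCR98, Chapters 2 and 9].

**(A1) Dimension.** Dimension is a topological invariant and is preserved by surjections with finite fibres. For non-empty $S$, we have $\dim(\overline S\setminus S)<\dim S$.

Let $V$ be a vector space, and suppose every slice of $\mathcal B\subseteq T\times V$ over a point of $T$ has codimension at least $n$ in $V$. Then $\dim\mathcal B\le\dim T+\dim V-n$. For generic $v\in V$, the slice over $v$ has dimension at most $\dim T-n$.

**(A2) Stratification.** Given finitely many maps on a set, there is a finite partition of it into smooth semialgebraic manifolds on which all the maps are smooth and of constant rank.

Suppose $x:R\to W$ is injective and $\dim W\le n$. Off a closed subset of $R$ of dimension less than $n$, the map $x$ is a smooth embedding onto an open subset of $W$. To see this, partition both sets so that $x$ maps strata diffeomorphically to strata. Then discard the strata of dimension less than $n$, their closures, and the frontiers of all strata.

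**(A3) Choice and extension.** Surjections have sections, and equivalence relations have sets of representatives. A set has finitely many components, and each is semialgebraic. Compact pairs can be triangulated. A continuous function on a closed subset extends continuously and semialgebraically to the ambient set.

**(A4) Small neighbourhoods.** Let $\delta\ge0$ be a continuous function on a compact set, and let $\varepsilon>0$ be small. Then $\{\delta<\varepsilon\}$ deformation retracts to $\{\delta=0\}$, and $\{\delta>0\}$ deformation retracts semialgebraically to $\{\delta\ge\varepsilon\}$.

If a continuous involution preserves $\delta$ and acts freely on $\{\delta>0\}$, the second retraction can be chosen equivariant. One constructs it on the quotient and lifts it.
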